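\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\conv}{conv}

\title[Bosonic Fock Spaces and the Cluster Value Problem]{Bosonic Fock Spaces and the Failure of the Cluster Value and Corona Theorems on Balls of Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cluster value problem for holomorphic functions on the unit ball of a complex Banach space is answered in the negative. Polynomials are linearized on a truncated bosonic Fock space, where Tverberg's theorem yields many well-separated mixtures of coherent states having the same Fock vector. From these we obtain a uniformly convex norm on~$\ell_2$, arbitrarily close to the Hilbert norm, for which the cluster value theorem fails at the origin, both for~$H^\infty$ and for the algebra of uniformly continuous holomorphic functions. On the same ball the corona theorem fails for a linear functional and a quadratic polynomial. It is then shown that, after an arbitrarily small change of the norm, both theorems fail for~$H^\infty$ on every infinite-dimensional Banach space. In the opposite direction, the cluster value theorem is proved for~$H^\infty$ on the round ball of a Hilbert space.
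\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper, bosonic Fock spaces are used to settle a question on the spectra of algebras of holomorphic functions. Let~$B$ be the open unit ball of a complex Banach space~$X$, and let~$H^\infty(B)$ be the algebra of bounded holomorphic functions on~$B$. The \emph{corona problem} asks whether the point evaluations are dense in the spectrum of~$H^\infty(B)$. The \emph{cluster value problem} asks for less. Every character~$\varphi$ restricts on~$X^*$ to a point~$x$ of the bidual. The question is whether, for each single function~$f$, there is a net~$(x_\alpha)$ in~$B$ with
\begin{equation} \label{cvt}
x_\alpha \rightarrow x \;\text{ in the weak-$*$ topology} \qquad \text{and} \qquad f(x_\alpha) \rightarrow \varphi(f)\:.
\end{equation}
The same question is posed for the subalgebra~$A_u(B)$ of uniformly continuous functions (precise definitions are given in Section~\ref{secfibers}).

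For the disc, the cluster value theorem is due to Schark~\cite{schark} and preceded Carleson's corona theorem~\cite{carleson}. For the ball of~$\C^n$ it was proved by McDonald~\cite{mcdonald}. The problem for Banach spaces was formulated by Aron, Carando, Gamelin, Lassalle and Maestre~\cite{acglm}. They proved~\eqref{cvt} for~$H^\infty$ on the ball of~$c_0$, for~$A_u$ on the ball of a Hilbert space, and for~$A_u$ at the origin if~$X$ has a shrinking $1$-unconditional basis. Johnson and Ortega Castillo treated~$H^\infty$ on the ball of~$C(K)$ for dispersed~$K$~\cite{jo1}, and they reduced the separable case to $\ell_1$-sums of finite-dimensional spaces~\cite{jo2}. Carando, Galicer, Muro and Sevilla-Peris~\cite{cgms} proved the analogue for entire functions of bounded type when~$X^*$ has the bounded approximation property. To our knowledge, no ball was known on which the cluster value theorem or the corona theorem fails. The classical counterexamples to the corona theorem, by Cole (see~\cite{gamelin}) and Sibony~\cite{sibony}, are a Riemann surface and a non-convex pseudoconvex domain.

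Our results are the following.
\begin{itemize}
\item[(a)] There is a uniformly convex norm on~$\ell_2$, arbitrarily close to the Hilbert norm, for which the cluster value theorem fails at the origin for both~$A_u(B)$ and~$H^\infty(B)$. The corona theorem fails on this ball for two polynomials of degrees one and two (Theorem~\ref{thmhilbert} and Corollary~\ref{corhilbert}).
\item[(b)] On every infinite-dimensional complex Banach space, the equivalent norms for which both theorems fail for~$H^\infty(B)$ are dense (Theorem~\ref{thmgeneral}).
\item[(c)] On the round ball of a Hilbert space, the cluster value theorem holds for~$H^\infty(B)$ at every point (Theorem~\ref{thmround} and Corollary~\ref{corround}).
\end{itemize}
By~(a) and~(b), the positive results of~\cite{acglm, jo1} quoted above do not survive small changes of the norm. Statement~(c) extends the Hilbert space theorem of~\cite{acglm} from~$A_u$ to~$H^\infty$.

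The method for~(a) and~(b) has a parallel in the work of Finster and Kamran on causal variational principles~\cite[Section~7.3]{fk}. They send a vector~$y$ to its \emph{coherent state}~$\Upsilon(y)$ in a bosonic Fock space, so that a nonlinear holomorphic map becomes linear, and they separate the terms of the resulting identities by varying phases. We apply two similar steps to the unknown solution of a B\'ezout equation. Polynomials of degree at most~$N$ on~$\C^n$ become linear functionals on a Fock space whose dimension is polynomial in~$n$. On the other hand, $\C^n$ contains exponentially many almost orthogonal unit vectors. Tverberg's theorem therefore divides these vectors into~$N+1$ classes which no polynomial of degree~$N$ can tell apart on average. We attach a different phase to each class, record this phase in one extra coordinate~$\zeta$, and build a unit ball from the convex hull of the resulting points. On this ball, $\zeta$ stays away from zero wherever a certain quadratic form is close to one. But no bounded holomorphic function can reproduce~$1/\zeta$ there.

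Several ingredients have earlier sources. Linearizing holomorphic maps is a classical device (see for example~\cite{mujica}). Tverberg's theorem was used to produce states with equal expectation values in quantum error correction by Knill, Laflamme and Viola~\cite{klv}. Averaging a B\'ezout equation over roots of unity goes back to Cole's example. The proof of~(c) uses H\"ormander's Koszul complex argument~\cite{hormander}.

Here is the plan of the paper. Section~\ref{secprelim} fixes notation and states the classical results that we use. Section~\ref{secmix} contains the finite-dimensional construction. Sections~\ref{sechilbert} and~\ref{secgeneral} prove~(a) and~(b). In Section~\ref{secround} the counterexamples are compared with the round ball, and~(c) is proved. Appendix~\ref{appkoszul} supplies the Koszul argument with holomorphic parameters.

Two limits of our results should be noted. They do not decide the corona problem for the round ball of a Hilbert space, and they do not decide it for any convex domain of fixed finite dimension.

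\section{Preliminaries} \label{secprelim}
\subsection{Fibers and Cluster Sets} \label{secfibers}
Let~$\A$ be one of the algebras~$A_u(B)$ and~$H^\infty(B)$, with the supremum norm. Its spectrum~$M(\A)$ is the compact space of non-zero multiplicative linear functionals. Since~$X^* \subset \A$, every~$\varphi \in M(\A)$ determines a point~$\varphi|_{X^*}$ of the closed unit ball of~$X^{**}$. The \emph{fiber}~$M_x(\A)$ consists of all~$\varphi$ with~$\varphi|_{X^*}=x$. The \emph{cluster set}~$\Cl(f,x)$ consists of all limits of~$f(x_\alpha)$, where~$(x_\alpha)$ is a net in~$B$ converging weak-$*$ to~$x$.

\begin{Def}
The \textbf{cluster value theorem} holds for~$\A$ at~$x$ if
\[ \Cl(f,x) = \big\{ \varphi(f) \:\big|\: \varphi \in M_x(\A) \big\} \qquad \text{for all~$f \in \A$}\:. \]
The \textbf{corona theorem} holds for~$\A$ if the evaluations at points of~$B$ are dense in~$M(\A)$.
\end{Def} \noindent
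The inclusion~``$\subset$'' always holds, because~$M(\A)$ is compact. The corona theorem implies the cluster value theorem at every point. Both can be disproved by a single B\'ezout equation:

\begin{Lemma} \label{lemmabezout}
Let~$f \in \A$, $\ell \in X^*$ and~$c \in \C$ satisfy~$\inf_B \big( |\ell| + |c-f| \big) > 0$. Assume that~$\ell$ and~$c-f$ lie in a proper ideal~$I$ of~$H^\infty(B)$. Then the cluster value theorem and the corona theorem fail for~$\A$. If~$X^* \subset I$, the former fails at the origin.
\end{Lemma}
\begin{proof}
Choose a character of~$H^\infty(B)$ which vanishes on~$I$, let~$\varphi$ be its restriction to~$\A$, and set~$x=\varphi|_{X^*}$. Then~$\varphi(f)=c$ and~$x(\ell)=0$, and~$x=0$ if~$X^* \subset I$. Along any net in~$B$ converging weak-$*$ to~$x$ we have~$\ell(x_\alpha) \rightarrow 0$, so that~$f(x_\alpha)$ stays away from~$c$. Hence~$c \notin \Cl(f,x)$.
\end{proof}

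\subsection{Truncated Fock Spaces and Coherent States} \label{secfock}
We endow~$\C^n$ with the standard scalar product and norm. The bosonic Fock space with at most~$N$ particles and its coherent states are
\[ \Fock_N := \bigoplus_{k=0}^N \big( (\C^n)^{\otimes k} \big)_{\rm s} \qquad \text{and} \qquad
\Upsilon_N(y) := \sum_{k=0}^N \frac{y^{\otimes k}}{\sqrt{k!}} \:, \]
where the index~s indicates symmetric tensors. In the occupation number basis, the components of~$\Upsilon_N(y)$ are non-zero real multiples of the monomials of degree at most~$N$. Thus for every polynomial~$P$ of degree at most~$N$ there is a linear functional~$\Lambda_P$ on~$\Fock_N$ with
\begin{equation} \label{linearize}
P(y) = \Lambda_P \big( \Upsilon_N(y) \big) \qquad \text{for all~$y \in \C^n$}\:.
\end{equation}
For~$y \in \R^n$, the vectors~$\Upsilon_N(y)$ lie in a real subspace of dimension~$\binom{n+N}{N}$. We also need the quadratic form
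\[ Q(y) := \sum_i y_i^2 \:. \]
It satisfies~$|Q(y)| \leq \|y\|^2$, and~$Q(y)=1$ for real unit vectors.

\subsection{Three Classical Results} \label{secclassical}
\begin{Thm} \textbf{\em (Tverberg~\cite{tverberg})} \label{thmtverberg}
Every family of~$N(D+1)+1$ points in~$\R^D$ can be partitioned into~$N+1$ subfamilies whose convex hulls have a common point.
\end{Thm}

\begin{Thm} \textbf{\em (Day~\cite{day})} \label{thmday}
In every infinite-dimensional Banach space~$X$ there are sequences~$(u_i)$ in~$X$ and~$(u_i^*)$ in~$X^*$ with~$\|u_i\|=\|u_i^*\|=1$ and~$u_i^*(u_j)=\delta_{ij}$.
\end{Thm} \noindent
The usual induction works over~$\C$. Let~$E$ be the span of~$u_1, \ldots, u_k$. By the Krein--Krasnoselskii--Milman lemma~\cite[Lemma~2.c.8]{lt}, applied to the underlying real spaces, the common kernel of~$u_1^*, \ldots, u_k^*$ contains a unit vector~$u_{k+1}$ at distance one from~$E$. The Hahn--Banach theorem then gives~$u_{k+1}^*$.

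\begin{Thm} \textbf{\em (\O vrelid~\cite{ovrelid})} \label{thmdbar}
Let~$D$ be the Euclidean unit ball of~$\C^m$ and~$q \geq 1$. There is a bounded linear operator~$S$ from the $\dbar$-closed $(0,q)$-forms with coefficients in~$L^\infty(D)$ to the $(0,q-1)$-forms with coefficients in~$L^\infty(D)$ such that~$\dbar S w = w$ in the sense of distributions.
\end{Thm} \noindent
The last theorem is needed only for statement~(c).

\section{Mixtures of Coherent States with the Same Fock Vector} \label{secmix}
\subsection{Construction of the Mixtures}
\begin{Prp} \label{prpmix}
There is an integer~$c_1$ with the following property. Let~$N \in \N$ and~$n=n_N:=c_1 N$. Then there are finitely many points~$x_j=(\zeta_j, y_j) \in \C \times \R^n$ and weights~$p_j \geq 0$ with~$\sum_j p_j=1$ such that
\begin{equation} \label{almost}
|\zeta_j|=1\:, \qquad \|y_j\|=1\:, \qquad |\la y_i, y_j \ra| \leq \frac{1}{16} \quad \text{for~$i \neq j$}\:,
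\end{equation}
and such that every polynomial~$G$ on~$\C^{1+n}$ of degree less than~$N$ satisfies
\begin{equation} \label{cancel}
\sum_j p_j\, \zeta_j\, G(x_j) = 0 \:.
\end{equation}
\end{Prp}
\begin{proof}
Set~$D=\binom{n+N}{N}$ and~$M=N(D+1)+1$. Since~$D \leq (e(1+c_1))^N$, a sufficiently large~$c_1$ ensures for all~$N$ that~$D \leq e^{n/2048}$ and
\[ M \leq 3nD \leq e^{n/1024} \:. \]
Choose~$y_1, \ldots, y_M$ independently and uniformly from~$\{\pm n^{-1/2}\}^n$. By Hoeffding's inequality, a given pair violates the last condition in~\eqref{almost} with probability at most~$2e^{-n/512}$. There are fewer than~$\frac{1}{2}\,e^{n/512}$ pairs. Hence there is a choice for which no pair violates it.

We apply Theorem~\ref{thmtverberg} to the coherent states~$\Upsilon_N(y_j)$. This gives a partition of the indices into classes~$I_0, \ldots, I_N$, numbers~$\lambda_j \geq 0$ and a vector~$\Psi \in \Fock_N$ with
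\begin{equation} \label{samevector}
\sum_{j \in I_a} \lambda_j = 1 \qquad \text{and} \qquad \sum_{j \in I_a} \lambda_j\, \Upsilon_N(y_j) = \Psi \qquad \text{for~$a=0,\ldots,N$}\:.
\end{equation}
Let~$\omega=e^{2\pi i/(N+1)}$. For~$j \in I_a$ we set~$\zeta_j=\omega^a$ and~$p_j=\lambda_j/(N+1)$.

It suffices to verify~\eqref{cancel} for~$G(\zeta,y)=\zeta^k P(y)$ with~$k<N$ and~$\deg P<N$. By~\eqref{linearize} and~\eqref{samevector},
\[ \sum_j p_j\, \zeta_j^{k+1}\, P(y_j) = \frac{\Lambda_P(\Psi)}{N+1}\: \sum_{a=0}^N \omega^{a(k+1)} \:. \]
The last sum vanishes because~$1 \leq k+1 \leq N$.
\end{proof}

For every~$N$ we fix such points and weights. When several values of~$N$ occur together, we write~$x_j^N=(\zeta_j^N, y_j^N)$.

\subsection{Averages of Bounded Holomorphic Functions}
The identity~\eqref{cancel} extends to bounded functions with an exponentially small error.

\begin{Lemma} \label{lemmaaverage}
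Let~$g$ be holomorphic on an open subset of~$\C^{1+n}$ which contains the discs~$\{ z x_j : |z|<1 \}$, and assume that~$|g| \leq C$ on these discs. Then for~$|z|=\rho<1$,
\[ \Big| \sum_j p_j\, z \zeta_j\, g(z x_j) \Big| \leq \frac{C\, \rho^{N+1}}{1-\rho} \:. \]
\end{Lemma}
\begin{proof}
Let~$G_k$ be the homogeneous Taylor polynomial of degree~$k$ of~$g$ at the origin. Then~$g(z x_j)=\sum_k z^k\, G_k(x_j)$ for~$|z|<1$, and Cauchy's inequality in the variable~$z$ gives~$|G_k(x_j)| \leq C$. By~\eqref{cancel}, the terms with~$k<N$ do not contribute to the average. The other terms contribute at most~$C \sum_{k \geq N} \rho^{k+1}$.
\end{proof}

\subsection{The Convex Hull}
While polynomials of low degree do not distinguish the classes, convex geometry does.

\begin{Lemma} \label{lemmahull}
Let~$(\zeta_j, y_j)$ be a finite family in~$\C \oplus Y$, with~$Y$ a Hilbert space, which satisfies~\eqref{almost}. Let~$(\zeta,y)=\sum_j c_j\, (\zeta_j, y_j)$ with~$c_j \in \C$ and~$\sum_j |c_j| \leq 1$. Then~$|\zeta| \leq 1$, $\|y\| \leq 1$ and
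\[ |\zeta| \leq \tfrac{1}{2} \quad \Longrightarrow \quad \|y\| \leq 0.91 \:. \]
\end{Lemma}
\begin{proof}
The first two bounds follow from the triangle inequality. Let~$m=\max_j |c_j|$. Then~$|\zeta| \geq m-(1-m)$ and
\[ \|y\|^2 \leq \sum_j |c_j|^2 + \frac{1}{16} \Big( \sum_j |c_j| \Big)^2 \leq m + \frac{1}{16} \leq \frac{1+|\zeta|}{2} + \frac{1}{16} \:. \]
For~$|\zeta| \leq 1/2$ the right side is at most~$13/16<0.91^2$.
\end{proof}

The constants in Lemma~\ref{lemmahull} do not depend on~$N$, whereas the bound in Lemma~\ref{lemmaaverage} tends to zero. Both counterexamples rest on this discrepancy.

\section{A Counterexample on Hilbert Space with Quadratic Data} \label{sechilbert}
\subsection{The Norm}
We realize~$\ell_2$ as the orthogonal sum
\[ H = \C \oplus \bigoplus_{N=1}^\infty \C^{n_N} \]
and denote its round open unit ball by~$B_H$. For~$x=(\xi,y) \in H$ with~$\xi \in \C$ we set~$\ell(x)=\xi$ and~$Q(x)=Q(y)$. We fix~$0<t \leq 1/16$. Let~$K$ be the absolutely convex hull of all the points~$(t\zeta_j^N, y_j^N)$, where~$y_j^N$ is placed in the $N^\text{th}$ summand. We define
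\[ B_0 := \text{interior of } \conv \big( K \cup (1-t)\, \overline{B_H} \big) \:. \]
This set is open, convex and balanced, and
\begin{equation} \label{close}
(1-t)\, B_H \subset B_0 \subset (1+t)\, B_H \:.
\end{equation}
It is therefore the unit ball of an equivalent norm~$\|.\|_0$.

\begin{Lemma} \label{lemmaslab}
Set~$r_0 := 1-t^2/8$. If~$(\xi,y) \in B_0$ and~$|\xi|<t/8$, then~$\|y\| \leq r_0$.
\end{Lemma}
\begin{proof}
Write~$(\xi,y)=\theta\,(t\zeta,y')+(1-\theta)\,b$ with~$\theta \in [0,1]$, $(t\zeta,y') \in K$ and~$\|b\| \leq 1-t$. Vectors in different summands are orthogonal, so Lemma~\ref{lemmahull} applies to~$(\zeta,y')$. Moreover,
\[ \|y\| \leq \theta\, \|y'\| + (1-\theta)(1-t) \:. \]
If~$1-\theta \geq t/8$, the right side is at most~$1-(1-\theta)\,t \leq r_0$. Otherwise~$\theta>1/2$ and
\[ \theta\, t\, |\zeta| \leq |\xi| + (1-\theta) < t/4 \:. \]
Then~$|\zeta|<1/2$, so that~$\|y'\| \leq 0.91 \leq 1-t$ and~$\|y\| \leq 1-t \leq r_0$.
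\end{proof}

\subsection{An Unsolvable B\'ezout Equation}
\begin{Thm} \label{thmhilbert}
Let~$r_0<\sigma \leq 1$, and let~$B$ be the open unit ball of any norm on~$H$ with~$\sigma B_0 \subset B \subset B_0$. Let~$c \in \C$ with~$r_0^2<|c|<\sigma^2$. Then
\begin{equation} \label{lower}
\inf_B \big( |\ell| + |c-Q| \big) > 0 \:,
\end{equation}
but the ideal of~$H^\infty(B)$ generated by~$c-Q$ and all continuous linear functionals is proper. In particular, the equation
\begin{equation} \label{bezout}
\ell\, g_1 + (c-Q)\, g_2 = 1
\end{equation}
has no solution~$g_1, g_2 \in H^\infty(B)$.
\end{Thm}
\begin{proof}
By Lemma~\ref{lemmaslab}, at every point of~$B$ either~$|\ell| \geq t/8$ or~$|Q| \leq r_0^2$. This gives~\eqref{lower}.

Suppose that the ideal is not proper. Then
\begin{equation} \label{finitesum}
1 = (c-Q)\, g + \sum_{i=1}^m \ell_i\, g_i
\end{equation}
with~$\ell_i \in H^*$ and~$g, g_i \in H^\infty(B)$. We decompose~$\ell_i(\xi,y)=\alpha_i\, \xi+\ell_i'(y)$ and set~$h=\sum_i \alpha_i\, g_i$. Let~$\varepsilon_{i,N}$ be the norm of the restriction of~$\ell_i'$ to~$\C^{n_N}$ with respect to the Hilbert norm. These numbers are square summable in~$N$ and thus tend to zero.

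Fix~$N$ and consider the linear map
\[ A \::\: \C^{1+n_N} \rightarrow H \:,\qquad A(\zeta,y) = \sigma\, (t\zeta,y) \:. \]
For~$|z|<1$ we have~$A(z x_j) \in \sigma z K \subset \sigma B_0 \subset B$. Hence Lemma~\ref{lemmaaverage} applies to~$h \circ A$. Choose~$z$ with~$(\sigma z)^2=c$. Its modulus~$\rho$ is smaller than one and does not depend on~$N$. At the points~$a_j=A(z x_j)$ we have~$Q(a_j)=c$, so that~\eqref{finitesum} becomes
\[ 1 = \sigma t\; z \zeta_j\, h(a_j) + \sum_{i=1}^m \ell_i'(\sigma z\, y_j)\: g_i(a_j) \:. \]
Multiplying by~$p_j$ and summing over~$j$, we obtain
\[ 1 \leq \frac{\|h\|_\infty\, \rho^{N+1}}{1-\rho} + \sum_{i=1}^m \varepsilon_{i,N}\, \|g_i\|_\infty \:. \]
The right side tends to zero as~$N \rightarrow \infty$, which is impossible.
\end{proof}

\begin{Corollary} \label{corhilbert}
For every~$\varepsilon>0$ there is a non-empty open set of equivalent norms on~$\ell_2$, all within a factor~$1+\varepsilon$ of the Hilbert norm, for which the cluster value theorem at the origin and the corona theorem fail for both~$A_u(B)$ and~$H^\infty(B)$. This set contains uniformly convex norms.
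\end{Corollary}
\begin{proof}
Consider the norms~$\nu$ for which there are~$a>1$ and~$b<1/r_0$ with
\[ a\, \|.\|_0 \leq \nu \leq b\, \|.\|_0 \:. \]
They form an open set for uniform convergence on~$B_H$. By~\eqref{close}, they are within a factor~$1+\varepsilon$ of the Hilbert norm if~$t$ is small. Theorem~\ref{thmhilbert} applies to each of them with~$\sigma=1/b$. Since~$Q \in A_u(B)$, Lemma~\ref{lemmabezout} gives the asserted failures.

For small~$\alpha>0$, the norm~$\nu=(\|.\|_0^2+\alpha\, \|.\|^2)^{1/2}$ belongs to this set. The convexity of~$\|.\|_0^2$ and the parallelogram law give
\[ \nu(x+x')^2 + \alpha\, \|x-x'\|^2 \leq 2\, \nu(x)^2 + 2\, \nu(x')^2 \:, \]
so~$\nu$ is uniformly convex.
\end{proof}

The proof also has a finite-dimensional content. On the convex domain~$B \cap (\C \oplus \C^{n_N})$, every solution of~\eqref{bezout} satisfies~$\|g_1\|_\infty \geq (1-\rho)\, \rho^{-N-1}$. Since~$n_N=c_1 N$, the corona constants of these domains grow at least exponentially in the dimension. The data have degree at most two, and their upper and lower bounds do not depend on the dimension.

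\section{Counterexamples on Every Infinite-Dimensional Banach Space} \label{secgeneral}
A general Banach space need not carry a quadratic form like~$Q$ which works for all~$N$ at once. We therefore place the finite-dimensional examples on separate flat faces of the ball, and we single out each face by a high power of a linear functional.

\begin{Thm} \label{thmgeneral}
Let~$X$ be an infinite-dimensional complex Banach space with open unit ball~$B_X$, and let~$0<t \leq 1/2$. There is an equivalent norm whose open unit ball~$B$ satisfies
\[ (1-t)\, B_X \subset B \subset (1+2t)\, B_X \:, \]
together with~$\ell \in X^*$ and~$F \in H^\infty(B)$, such that~$\inf_B (|\ell|+|F|)>0$ and such that~$\ell\, g_1+F g_2=1$ has no solution in~$H^\infty(B)$. Consequently, the cluster value theorem and the corona theorem fail for~$H^\infty(B)$.
\end{Thm} \noindent
The proof occupies the rest of this section.

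\subsection{A Ball with Prescribed Faces}
We relabel the biorthogonal system of Theorem~\ref{thmday} as
\[ (e,\ell)\:, \qquad (v_N, v_N^*)\:, \qquad (w_{N,i}, w_{N,i}^*) \qquad \text{with~$N \in \N$ and~$1 \leq i \leq n_N$}\:. \]
We introduce the operators~$J_N : \C^{n_N} \rightarrow X$ and~$T_N : X \rightarrow \C^{n_N}$ by
\[ J_N y = \frac{t}{\sqrt{n_N}} \sum_i y_i\, w_{N,i} \qquad \text{and} \qquad T_N x = \frac{\sqrt{n_N}}{t}\: \big( w_{N,i}^*(x) \big)_i \:. \]
Then~$T_N J_N$ is the identity, $\|J_N\| \leq t$ and~$\|T_N\| \leq R_N := n_N/t$. Let~$K_N \subset \C^{1+n_N}$ be the absolutely convex hull of the points~$x_j^N$. We set
\begin{align*}
C_N &:= \big\{ \lambda v_N + t\zeta e + J_N y \:\big|\: |\lambda| \leq 1,\; (\zeta,y) \in K_N \big\} \\
B &:= \text{interior of } \conv \Big( (1-t)\, \overline{B_X} \,\cup\, \bigcup_N C_N \Big) \:.
\end{align*}
Each~$C_N$ is absolutely convex and contained in~$(1+2t)\, \overline{B_X}$. Hence~$B$ is the unit ball of an equivalent norm and satisfies the inclusions in the theorem. Moreover, $s\, C_N \subset B$ for~$0 \leq s<1$.

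Fix~$N$. Every~$x \in B$ can be written as
\[ x = \theta\, \big( \lambda v_N + t\zeta e + J_N y \big) + (1-\theta)\, b \:, \]
where~$\theta \in [0,1]$, $|\lambda| \leq 1$, $(\zeta,y) \in K_N$, and~$b$ lies in the convex hull of~$(1-t)\, \overline{B_X}$ and the sets~$C_M$ with~$M \neq N$. Both~$v_N^*$ and~$T_N$ vanish on these sets~$C_M$. Therefore,
\[ |v_N^*(b)| \leq 1-t\:, \qquad \|T_N b\| \leq R_N\:, \qquad |\ell(b)| \leq 1\:, \qquad |v_M^*(b)| \leq 1 \:. \]
It follows that
\begin{align}
|v_N^*(x)| &\leq 1-t\,(1-\theta)\:, & |v_M^*(x)| &\leq 1-\theta \quad \text{for~$M \neq N$}\:, \label{est1} \\
\|T_N x\| &\leq \|y\| + (1-\theta)\, R_N\:, & \theta\, t\, |\zeta| &\leq |\ell(x)| + (1-\theta) \:. \label{est2}
\end{align}

\subsection{A Function which Peaks at the Faces}
Set~$\tau_N=t/(100\, R_N)$ and choose integers~$d_N \geq N$ with
\begin{equation} \label{dchoice}
(1-t\tau_N)^{d_N}\, (1+R_N)^2 \leq \frac{2^{-N}}{100} \:.
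\end{equation}
We define
\[ f_N(x) := v_N^*(x)^{d_N}\; Q(T_N x) \qquad \text{and} \qquad f := \sum_{N=1}^\infty f_N \:. \]

\begin{Lemma} \label{lemmapeak}
The function~$f$ belongs to~$H^\infty(B)$. If~$x \in B$ and~$|\ell(x)|<t/8$, then~$|f(x)| \leq 0.86$.
\end{Lemma}
\begin{proof}
Let~$U_N := \{ x \in B : |v_N^*(x)|>1-t\tau_N \}$. On~$B \setminus U_N$, the estimates~\eqref{est2} and~\eqref{dchoice} give~$|f_N| \leq 2^{-N}/100$.

Now let~$x \in U_N$. The first inequality in~\eqref{est1} shows that~$1-\theta<\tau_N \leq t/100$. By the second, $x \notin U_M$ for all~$M \neq N$. Thus the sets~$U_N$ are pairwise disjoint. By~\eqref{est2},
\[ |f_N(x)| \leq \big( \|y\|+0.01 \big)^2 \leq 1.03 \:. \]
If in addition~$|\ell(x)|<t/8$, then~\eqref{est2} yields~$\theta\, |\zeta|<1/8+1/100$ and hence~$|\zeta|<1/2$. Lemma~\ref{lemmahull} then gives~$|f_N(x)| \leq 0.92^2<0.85$.

Summing over~$N$, we find that~$|f| \leq 1.04$ on~$B$, and that~$|f| \leq 0.86$ where~$|\ell|<t/8$. Finally, $f_N$ is a homogeneous polynomial of degree~$d_N+2 \geq N$ which is bounded by~$1.03$ on~$B$. So the series converges uniformly on~$sB$ for every~$s<1$, and~$f$ is holomorphic.
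\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmgeneral}]
Set~$F=0.9-f$. By Lemma~\ref{lemmapeak}, $|\ell|+|F| \geq \min(t/8,\, 0.04)$ on~$B$. Suppose that~$\ell\, g_1+F g_2=1$ with~$g_1, g_2 \in H^\infty(B)$.

Let~$\rho=0.96$. Given~$N$, choose~$\lambda \in (0,1)$ with~$\lambda^{d_N} \rho^2=0.9$, and consider the affine map
\[ A \::\: \C^{1+n_N} \rightarrow X \:,\qquad A(\zeta,y) = \lambda v_N + t\zeta e + J_N y \:. \]
For~$|z|<1$ we have~$A(z x_j) \in \max(\lambda,|z|)\, C_N \subset B$. Hence Lemma~\ref{lemmaaverage} applies to~$g_1 \circ A$. At the points~$a_j=A(\rho x_j)$, all~$f_M$ with~$M \neq N$ vanish, and~$f_N(a_j)=\lambda^{d_N} \rho^2=0.9$. Thus~$F(a_j)=0$ and
\[ 1 = t\, \rho\, \zeta_j\, g_1(a_j) \qquad \text{for all~$j$}\:. \]
Averaging with the weights~$p_j$ gives~$1 \leq t\, \|g_1\|_\infty\, \rho^{N+1}/(1-\rho)$, which is false for large~$N$. The last assertion of the theorem follows from Lemma~\ref{lemmabezout}.
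\end{proof}

\section{Comparison with the Round Ball of a Hilbert Space} \label{secround}
In the ball~$B_0$ of Section~\ref{sechilbert}, the phase of the coordinate~$\xi$ is tied to the remaining coordinates. In the round ball, by contrast, the coordinates orthogonal to any finite-dimensional subspace can be rotated independently. We now show that this symmetry makes every equation of the type~\eqref{bezout} solvable. One cannot simply solve a $\dbar$-equation on the ball, because even continuously differentiable closed forms on a Hilbert space need not be locally exact (this is an example of Coeur\'e; see~\cite[Section~1]{lempert}). Instead, we solve it on finite-dimensional slices and assemble the solutions by averaging over a phase.

\begin{Thm} \label{thmround}
Let~$B$ be the open unit ball of a complex Hilbert space~$H$, and let~$H=\C^k \oplus H'$ be an orthogonal decomposition with coordinates~$z=(z',z'')$. Let~$a \in \C^k$, $f \in H^\infty(B)$ and~$\delta>0$ satisfy
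\[ |f(z)| + \|z'-a\| \geq \delta \qquad \text{for all~$z \in B$}\:. \]
Then there are~$g_0, \ldots, g_k \in H^\infty(B)$ with
\begin{equation} \label{roundbezout}
f\, g_0 + \sum_{i=1}^k (z_i-a_i)\, g_i = 1 \:.
\end{equation}
\end{Thm}
\begin{proof}
Let~$D$ be the unit ball of~$\C^{k+1}$ with coordinates~$(z',s)$, and let~$W$ be the open unit ball of~$H'$. For~$(z',s) \in D$ and~$\eta \in W$, the point~$(z',s\eta)$ lies in~$B$. We set
\[ F_0(z',s,\eta) = f(z',s\eta) \qquad \text{and} \qquad F_i(z',s,\eta) = z_i-a_i \quad (i=1,\ldots,k)\:. \]
Let~$\chi(z')$ be a smooth function which equals one for~$\|z'-a\| \leq \delta/4$ and vanishes for~$\|z'-a\| \geq \delta/2$. On its support we have~$|F_0| \geq \delta/2$. The functions
\[ \gamma_0 = \frac{\chi}{F_0} \qquad \text{and} \qquad \gamma_i = (1-\chi)\: \frac{\overline{z_i-a_i}}{\|z'-a\|^2} \]
satisfy~$\sum_{i=0}^k F_i\, \gamma_i=1$. They are smooth on~$D$, bounded, and holomorphic in~$\eta$. The same is true for their $\dbar$-derivatives on~$D$, because~$\dbar \gamma_0=(\dbar \chi)/F_0$. By Lemma~\ref{lemmakoszul}, there are bounded holomorphic functions~$G_i$ on~$D \times W$ with~$\sum_i F_i\, G_i=1$.

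The functions~$F_i$ are invariant under~$(s,\eta) \mapsto (e^{i\theta}s, e^{-i\theta}\eta)$. Averaging over~$\theta$, we may assume that the~$G_i$ are invariant too. Given~$(z',z'') \in B$, the function
\[ s \mapsto G_i \big( z',s,z''/s \big) \]
is holomorphic on the annulus~$\|z''\|<|s|<(1-\|z'\|^2)^{1/2}$ and constant on circles. It is therefore constant, and we denote its value by~$g_i(z',z'')$. Near any point of~$B$ the number~$s$ can be kept fixed, so~$g_i$ is holomorphic. It is bounded, and~\eqref{roundbezout} follows from the identity for the~$G_i$.
\end{proof}

\begin{Corollary} \label{corround}
Let~$B$ be the open unit ball of a complex Hilbert space. The cluster value theorem holds for~$H^\infty(B)$ at every point of the closed ball.
\end{Corollary}
\begin{proof}
Let~$\varphi \in M_x(H^\infty(B))$ and~$f \in H^\infty(B)$, and suppose that~$c := \varphi(f)$ is not in~$\Cl(f,x)$. Then~$|f-c|$ is bounded from below on the intersection of~$B$ with a weak neighborhood of~$x$. This neighborhood contains a set~$\{ \|z'-x'\|<\delta \}$ for a suitable decomposition~$H=\C^k \oplus H'$. Hence Theorem~\ref{thmround} applies to~$f-c$ and~$a=x'$. Applying~$\varphi$ to~\eqref{roundbezout} gives~$0=1$.
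\end{proof}

\appendix
\section{The Koszul Complex with Holomorphic Parameters} \label{appkoszul}
We carry out the argument of~\cite{hormander}, keeping track of a parameter. The operator~$\dbar$ acts on the variables of~$D$ only.

\begin{Lemma} \label{lemmakoszul}
Let~$D$ be the unit ball of~$\C^m$ and~$W$ an open subset of a complex Banach space. Let~$F_0, \ldots, F_k$ be bounded holomorphic functions on~$D \times W$. Let~$\gamma_0, \ldots, \gamma_k$ be functions on~$D \times W$ which are smooth on~$D$ and satisfy~$\sum_i F_i\, \gamma_i=1$. Assume that the~$\gamma_i$ and the coefficients of~$\dbar \gamma_i$ are bounded on~$D \times W$ and holomorphic on~$W$. Then there are bounded holomorphic functions~$G_i$ on~$D \times W$ with~$\sum_i F_i\, G_i=1$.
\end{Lemma}
\begin{proof}
By Cauchy's estimates, $F_i$, $\gamma_i$ and the coefficients of~$\dbar \gamma_i$ are bounded holomorphic maps from~$W$ to~$L^\infty(D)$. Let~$\K^{p,q}$ be the space of bounded holomorphic maps from~$W$ to the $(0,q)$-forms on~$D$ with values in~$\Lambda^p \C^{k+1}$ and coefficients in~$L^\infty(D)$. Let~$\iota : \K^{p,q} \rightarrow \K^{p-1,q}$ be the contraction with~$(F_0, \ldots, F_k)$ in the factor~$\Lambda^p \C^{k+1}$, and regard~$\gamma=(\gamma_0, \ldots, \gamma_k)$ as an element of~$\K^{1,0}$. Then
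\[ \iota^2=0\:, \qquad \iota\, \dbar = \dbar\, \iota\:, \qquad \iota(\gamma \wedge w) = w - \gamma \wedge \iota w \:. \]

We claim that for every~$w \in \K^{p,q}$ with~$\dbar w=0$ and~$\iota w=0$ there is~$v \in \K^{p+1,q}$ with~$\dbar v=0$ and~$\iota v=w$. The proof is by downward induction on~$p$. For~$p \geq k+1$ we have~$\gamma \wedge w=0$ and thus~$w=0$. For~$p \leq k$ we set~$v_1=\gamma \wedge w$, so that~$\iota v_1=w$. The form~$\dbar v_1=\dbar \gamma \wedge w$ lies in~$\K^{p+1,q+1}$ and is annihilated by both~$\dbar$ and~$\iota$. By the induction hypothesis, there is a closed~$v_2 \in \K^{p+2,q+1}$ with~$\iota v_2=\dbar v_1$. We apply the operator~$S$ of Theorem~\ref{thmdbar} componentwise. Since~$S$ is bounded and linear, $S v_2 \in \K^{p+2,q}$. The form
\[ v := v_1 - \iota\, S v_2 \]
satisfies~$\iota v=w$ and~$\dbar v=\dbar v_1-\iota v_2=0$. This proves the claim.

For~$w=1 \in \K^{0,0}$, the claim gives a bounded holomorphic map~$v$ from~$W$ to~$H^\infty(D)^{k+1}$ with~$\iota v=1$. Its components are the required functions~$G_i$.
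\end{proof}

\end{document}
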